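\documentclass[aps,pra]{revtex4}
\usepackage{amsmath}
\usepackage{amssymb}

\begin{document}

\title{Sharp power threshold for self-trapping in quadratic-cubic waveguides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exact power needed for self-trapping in the nonlinear Schr\"{o}dinger equation with defocusing quadratic and focusing cubic nonlinearities. The threshold is the power of the bright algebraic solitary wave. We prove that every finite-energy beam of smaller power decays uniformly to zero, whatever its shape, chirp or peak intensity. Below the threshold we also find the exact order of decay of the $L^3$ norm for beams of finite variance. A beam carrying exactly the threshold power either decays or approaches the algebraic wave along a sequence of distances. In particular, no other breather exists at or below this power. The proof uses a monotone functional in which the momentum density is weighted by an explicit function of the cumulative power.
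\end{abstract}

\maketitle

\section{Introduction}

A light beam in a nonlinear medium can overcome diffraction if it carries enough power \cite{Chiao}. Finding how much is enough is a basic problem of nonlinear optics. A solitary wave gives an upper bound for this power. A matching lower bound is harder, because it must exclude every trapped motion, including pulsating and irregular ones. For the nonlinear Schr\"{o}dinger (NLS) equation with the mass-critical pure power, the two bounds are known to agree \cite{Weinstein,Dodson}.

Here we consider the quadratic-cubic NLS equation, which has been used for non-centrosymmetric waveguides \cite{Pal} and for elongated condensates \cite{Fujioka}. Triki and Kruglov \cite{TK} listed closed-form waves for this model, among them a family of bright waves and a bright algebraic wave. Algebraic solitons for competing nonlinearities go back at least to Refs.~\cite{Hayata,Micallef}. The decay of perturbed solitons near an instability threshold was described by asymptotic and numerical methods in Ref.~\cite{PAK}.

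Much of the rigorous work on the nonlinearity $-|u|^{p-1}u+|u|^{q-1}u$, $p<q$, concerns a neighborhood of a solitary wave. In one dimension the orbital stability of the exponentially localized waves has been classified \cite{Ohta,KLT}. Fukaya and Hayashi proved that the algebraic wave is unstable when $2p+q>7$, and extended their theory to higher dimensions \cite{FH}. Our case $(p,q)=(2,3)$ lies on the excluded borderline.

Less is known for general data. Decay holds for purely defocusing powers \cite{Visciglia}, and local decay holds for small odd solutions \cite{Martinez}. Virial obstructions to breathers are given in Ref.~\cite{AC}. For the three-dimensional cubic-quintic equation, scattering has been proved in the region of positive virial and somewhat beyond it \cite{KOPV}. The result closest to ours is due to Bellazzini, Forcella and Georgiev \cite{BFG}. In dimension $d$, for $1+2/d<p<q<1+4/d$, they prove scattering of finite-variance data below a power that is strictly smaller than that of any standing wave. The sharp value is stated as an open problem in Ref.~\cite{BM}. Their range excludes the quadratic-cubic equation on the line, where both terms are of long range.

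In this paper we find the sharp threshold for decay in the quadratic-cubic equation, for all finite-energy data. Our starting point is the one-dimensional interaction Morawetz identity of Planchon and Vega \cite{PV} and of Colliander, Grillakis and Tzirakis \cite{CGT}. That identity weights the momentum density by the cumulative power, and its positivity fails before the threshold is reached. We use instead a nonlinear function of the cumulative power, built from the algebraic wave. Comparison with an extremal profile through mass transport is familiar from proofs of sharp inequalities \cite{CNV}. A one-dimensional multiplier for marginal densities also appears in recent work on blow-up \cite{Blowup}. The new ingredients here are the particular weight and the sharp inequality that it satisfies.

Section II introduces the model, proves the threshold theorem, and then treats critical beams, filaments and decay rates. Section III summarizes the results and their limits.

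\section{Model and sharp self-trapping threshold}

In the notation of Ref.~\cite{TK}, the field envelope obeys
\begin{equation}
iE_z-\frac{\alpha}{2}E_{xx}+\sigma|E|E+\nu|E|^2E=0. \label{phys}
\end{equation}
We assume $\alpha\sigma>0$ and $\alpha\nu<0$, which is the regime of the bright algebraic wave. Put $E=|\sigma/\nu|\,u(t,\xi)$, with $t=\sigma^2z/\nu$ and $\xi=\sqrt2\,|\sigma|x/\sqrt{|\alpha\nu|}$. Writing $x$ again for $\xi$, we get
\begin{equation}
iu_t+u_{xx}-|u|u+|u|^2u=0. \label{nls}
\end{equation}
The power is $P[u]=\int|u|^2dx$, and $\|\cdot\|_r$ is the norm of $L^r(\mathbb R)$.

The algebraic wave and its power are
\begin{equation}
\phi(x)=\frac{12}{9+2x^2},\qquad P_0=P[\phi]=\frac{4\sqrt2\,\pi}{3}. \label{phi}
\end{equation}
We use the name \emph{algebraic wave} for any of the solutions $e^{i(\beta x-\beta^2t+\theta)}\phi(x-x_0-2\beta t)$. The bright waves are $e^{i\omega t}\phi_\omega(x)$ with $\omega>0$, where
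\[
\phi_\omega(x)=\frac{3\omega}{\sqrt{1+\kappa^2}\cosh(\sqrt\omega\,x)-1},\qquad \kappa=3\sqrt{\omega/2}.
\]
From $\phi_\omega'^2=\omega\phi_\omega^2+\frac23\phi_\omega^3-\frac12\phi_\omega^4$, a quadrature gives
\begin{equation}
P[\phi_\omega]=P_0+\frac{4\sqrt2}{3}(\kappa-\arctan\kappa). \label{family}
\end{equation}
Thus every power $P\ge P_0$ is carried by a solitary wave. Our main result is that nothing is trapped below $P_0$.

\medskip\noindent\textbf{Theorem 1.} \emph{Let $u$ solve Eq.~(\ref{nls}) with $u(0)\in H^1(\mathbb R)$ and $P[u]=(1-\eta)P_0$, where $0<\eta<1$. Then}
\begin{equation}
\iint_{\mathbb R^2}|u|^6\,dx\,dt\le 70\,\eta^{-3/2}\sup_t\|u_x(t)\|_2<\infty, \label{L6}
\end{equation}
\emph{and $\|u(t)\|_\infty\to0$ as $t\to\pm\infty$. For every $P\ge P_0$ there is a solution of power $P$ that does not decay.}
\medskip

In the units of Eq.~(\ref{phys}), the threshold for $\int|E|^2dx$ is
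\begin{equation}
P_c=\frac{4\pi}{3}\,\frac{|\sigma|\,|\alpha|^{1/2}}{|\nu|^{3/2}}. \label{Pc}
\end{equation}
For example, the values $\alpha=1$, $\sigma=0.25$, $\nu=-0.5$ used in Ref.~\cite{TK} give $P_c=2\sqrt2\,\pi/3$.

We use the following standard facts \cite{Cazenave}. They also hold when the cubic term has any coefficient $\gamma>0$. Each datum in $H^1$ gives a unique solution in $C(\mathbb R;H^1)$, and ``solution'' always means one of these. It conserves the power, the momentum $\mathrm{Im}\int\bar uu_x\,dx$ and the energy
\[
H=\int\Big(|u_x|^2+\frac23|u|^3-\frac{\gamma}{2}|u|^4\Big)dx .
\]
It depends continuously on the datum in $H^1$, uniformly on bounded intervals of $t$. Data in $H^2$ give solutions in $C(\mathbb R;H^2)\cap C^1(\mathbb R;L^2)$.

Three simple consequences will be needed.

(A) Since $\|u\|_4^4\le P^{3/2}\|u_x\|_2$, each solution is bounded in $H^1$. Hence $u_t$ is bounded in $H^{-1}$, and interpolation gives $\|u(t)-u(t')\|_\infty\le C|t-t'|^{1/4}$. So $u$ is uniformly continuous on $\mathbb R^2$. In particular, $\int_0^\infty\|u\|_6^6\,dt<\infty$ implies $\|u(t)\|_\infty\to0$ as $t\to+\infty$, and likewise for negative $t$.

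(B) Two distributional solutions that are bounded in $H^1$ satisfy $\|u_1(t)-u_2(t)\|_2\le e^{C|t|}\|u_1(0)-u_2(0)\|_2$, by Gronwall's inequality.

(C) Consider a sequence of solutions with $\gamma_n\to1$ that is bounded in $L^\infty(\mathbb R;H^1)$. A subsequence converges, locally uniformly on $\mathbb R^2$, to a solution of Eq.~(\ref{nls}). Indeed, (A) and the Arzel\`a--Ascoli theorem give a distributional solution as the limit, and (B) identifies it with the solution having the same datum.

Parts 1--3 below prove Theorem 1. Parts 4--6 contain further results.

\begin{description}
\item[\textbf{1. Weighted momentum identity}]
\end{description}

The cumulative power of the algebraic wave, $\mu(y)=\int_0^y\phi^2$, maps $\mathbb R$ onto $(-P_0/2,P_0/2)$. On this interval we define smooth functions $a$, $k$ and $h$ by
\begin{equation}
a(\mu(y))=\phi(y),\qquad k=a^{-3},\qquad h(m)=\int_0^mk(m')\,dm'. \label{weights}
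\end{equation}
Since $1/\phi=\frac34+\frac16y^2$, we have $a'(\mu(y))=\phi'/\phi^2=-y/3$, and therefore $a''=-1/(3a^2)$. It follows that
\begin{equation}
0<a\le\frac43,\qquad aa'^2=\frac{4-3a}{6},\qquad (a^2a')'=1-a, \label{arel}
\end{equation}
\begin{equation}
h(\mu(y))=\int_0^y\frac{dy'}{\phi(y')}=\frac34y+\frac1{18}y^3. \label{hform}
\end{equation}

For $v\in H^1$ with $P[v]<P_0$, set
\[
\rho=|v|^2,\qquad j=\mathrm{Im}(\bar vv_x),\qquad m(x)=\int_{-\infty}^x\rho\,dx'-\frac{P[v]}2 .
\]
Then $m$ takes values in a compact subset of $(-P_0/2,P_0/2)$. From now on $a$, $k$, $h$ and their derivatives are evaluated at $m(x)$. Define
\begin{align}
I[v]&=\int hj\,dx,\qquad N[v]=\int k\rho^3dx,\\
K[v]&=\int\Big[k\Big(\rho_x^2+\frac13\rho^{5/2}-\frac12\rho^3\Big)+\frac12k'\rho^2\rho_x\Big]dx. \label{K}
\end{align}

\medskip\noindent\textbf{Lemma 1.} \emph{Let $v$ be a solution of}
\begin{equation}
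iv_t+v_{xx}-|v|v+\gamma|v|^2v=0 \label{gnls}
\end{equation}
\emph{with power $P<P_0$. Then}
\begin{equation}
\frac{dI}{dt}=K+\frac{1-\gamma}{2}N,\qquad |I|\le\frac{4\|v_x\|_2}{\sqrt{P_0-P}}. \label{ident}
\end{equation}

\noindent\emph{Proof.} For $H^2$ solutions the local conservation laws are
\begin{equation}
m_t=-2j,\qquad j_t=-S_x,\qquad S=2|v_x|^2-\frac12\rho_{xx}+\frac13\rho^{3/2}-\frac\gamma2\rho^2. \label{laws}
\end{equation}
Since $m_x=\rho$, they give $dI/dt=\int k(\rho S-2j^2)\,dx$. Now use
\[
\rho|v_x|^2-j^2=\frac14\rho_x^2,\qquad -\int k\rho\rho_{xx}\,dx=\int(k\rho_x^2+k'\rho^2\rho_x)\,dx .
\]
This yields the identity. The functionals $I$, $K$, $N$ are continuous on $\{v\in H^1:P[v]<P_0\}$. The integrated identity therefore extends to $H^1$ solutions by approximation of the data.

For the bound, define $Y$ by $\mu(Y)=P/2$. By Eq.~(\ref{hform}), $|h(\mu(y))|\,\phi(y)\le|y|$. Hence
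\[
\int h^2\rho\,dx=\int_{-P/2}^{P/2}h^2dm\le\int_{-Y}^Yy^2dy=\frac23Y^3 .
\]
Also $\phi(y)\le6/y^2$, so $P_0-P=2\int_Y^\infty\phi^2\le24/Y^3$. Thus $\int h^2\rho\,dx\le16/(P_0-P)$, and the Cauchy--Schwarz inequality finishes the proof. $\square$
\medskip

The choice $h=m$, $k=1$ gives the identity of Refs.~\cite{PV,CGT}, which does not suffice. With that choice $K$ vanishes at $\rho=\phi^2$, but its variational derivative there is $\frac92\phi^4-\frac{35}6\phi^3$, which is not constant. A power-preserving perturbation therefore makes $K$ negative, and it stays negative at slightly lower power. The ordinary virial $\int S\,dx$ fails in the same way, its derivative being $\phi^2-\frac32\phi$.

\begin{description}
\item[\textbf{2. Sharp positivity inequality}]
\end{description}

We compare a beam with the algebraic wave at equal values of the cumulative power, through the ratio
\[
f=|v|^3/a^3 .
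\]

\medskip\noindent\textbf{Lemma 2.} \emph{For every $v\in H^1$ with $P[v]<P_0$,}
\begin{equation}
K[v]\ge\frac1{324}\int a\,\min(f,1)\,(1-f)^2\rho\,dx\ge0. \label{key}
\end{equation}

\noindent\emph{Proof.} We write the integrand as an exact derivative plus three nonnegative terms. This is the classical device of calibration.

On the set $\{\rho>0\}$ let $\partial=\rho^{-1}\partial_x$, so that $\partial m=1$. With $w=|v|^3$ we have $K=\int_{\{\rho>0\}}L\rho\,dx$, where
\[
L=\frac49k(\partial w)^2+\frac13k'w\,\partial w+\frac13kw-\frac12kw^{4/3}.
\]
Substituting $w=a^3f$ and $k=a^{-3}$, and using Eq.~(\ref{arel}), we find
\begin{equation}
L=\frac49a^3(\partial f)^2+\frac53a^2a'f\,\partial f+\frac{4-3a}6f^2+\frac13f-\frac a2f^{4/3}. \label{Lf}
\end{equation}

Write $d=1-f$ and $d_+=\max(d,0)$, and introduce
\begin{equation}
D(f)=2d^2-d_+^4,\qquad G=\frac16a^2a'\,\big[5f^2+1-D(f)\big].
\end{equation}
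The function $G$ is locally absolutely continuous in $x$, and $|G_x|\le C\rho(1+|v_x|)$ is integrable. Since $D(0)=1$, $G$ tends to zero as $|x|\to\infty$ and vanishes on $\{\rho=0\}$. In particular $G_x=0$ almost everywhere on that set. Therefore
\begin{equation}
\int_{\{\rho>0\}}(\partial G)\rho\,dx=0. \label{exact}
\end{equation}
With $D'=dD/df$, Eq.~(\ref{arel}) gives
\[
\partial G=\frac{1-a}6(5f^2+1-D)+\frac16a^2a'(10f-D')\,\partial f .
\]
Subtracting this from Eq.~(\ref{Lf}), we obtain
\[
L-\partial G=\frac49a^3(\partial f)^2+\frac16a^2a'D'\,\partial f+\frac16(D-d^2)+\frac a6\big(2f^2-3f^{4/3}+1-D\big).
\]
Completing the square and using $aa'^2=(4-3a)/6$ once more, we arrive at
\begin{equation}
L-\partial G=\frac49a^3\Big(\partial f+\frac{3a'}{16a}D'\Big)^2+\frac{4-3a}{24}\Big(D-d^2-\frac{D'^2}{16}\Big)+\frac a{24}R(f), \label{sos}
\end{equation}
where
\[
R(f)=3f^2+10f-1-12f^{4/3}+d_+^4 .
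\]

The second term of Eq.~(\ref{sos}) is nonnegative, because $a\le4/3$, $d_+\le1$ and
\[
D-d^2-\frac{D'^2}{16}=d_+^4(1-d_+^2).
\]
For the third term we claim that
\begin{equation}
R(f)\ge\frac2{27}\min(f,1)(1-f)^2\qquad(f\ge0). \label{R}
\end{equation}
If $f\ge1$, then $R''=6-\frac{16}3f^{-2/3}\ge\frac23$. As $R(1)=R'(1)=0$, we get $R\ge\frac13(f-1)^2$.

If $0\le f\le1$, we use the binomial series
\[
(1-d)^{4/3}=1-\frac43d+\frac29d^2+\frac4{81}d^3+\sum_{l\ge4}c_ld^l .
\]
All the $c_l$ are positive, and setting $d=1$ shows that their sum is $5/81$. The last sum is thus at most $\frac5{81}d^4$. Since $R=12-16d+3d^2+d^4-12(1-d)^{4/3}$, it follows that
\[
R\ge\frac13d^2-\frac{16}{27}d^3+\frac7{27}d^4=\frac{d^2(1-d)(9-7d)}{27}\ge\frac2{27}fd^2 .
\]
This proves (\ref{R}). Integrating Eq.~(\ref{sos}) against $\rho\,dx$ and using Eq.~(\ref{exact}) gives (\ref{key}). $\square$

\begin{description}
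\item[\textbf{3. Decay below the threshold}]
\end{description}

\noindent\emph{Proof of Theorem 1.} If $u$ solves Eq.~(\ref{nls}) and $s>0$, then
\begin{equation}
v(t,x)=s^2u(s^2t,sx) \label{scale}
\end{equation}
solves Eq.~(\ref{gnls}) with $\gamma=s^{-2}$ and has power $s^3P[u]$. This scaling turns a deficit of power into a weaker focusing term.

Choose $s^3=1+\eta/2$. Then $P_0-P[v]\ge\eta P_0/2$. The inequality $s^3-3s+2\ge0$ gives $1-\gamma\ge\eta/(3s^3)$. Let $A=\sup_t\|u_x\|_2$, which is finite by (A). Then
\[
\sup_t\|v_x\|_2=s^{5/2}A,\qquad\iint|v|^6=s^9\iint|u|^6 .
\]
We integrate the identity (\ref{ident}) over $[-T,T]$ and let $T\to\infty$. Since $K\ge0$ and $k\ge27/64$, we obtain
\[
\frac{\eta}{6s^3}\cdot\frac{27}{64}\,s^9\iint|u|^6\le2\sup_t|I|\le8\Big(\frac2{\eta P_0}\Big)^{1/2}s^{5/2}A .
\]
As $s>1$ and $\frac{1024}9\sqrt{2/P_0}<70$, this proves (\ref{L6}). Uniform decay follows from (A). Sharpness follows from Eqs.~(\ref{phi}) and (\ref{family}). $\square$
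\medskip

In particular, every perturbation of the algebraic wave that lowers its power, however slightly, makes it disperse completely.

\begin{description}
\item[\textbf{4. Beams at the threshold}]
\end{description}

\noindent\textbf{Theorem 2.} \emph{Let $u$ be a solution of Eq.~(\ref{nls}) with $P[u]=P_0$. Exactly one of the following holds.}

\emph{(i) $\int_0^\infty\|u\|_6^6\,dt<\infty$, and $\|u(t)\|_\infty\to0$ as $t\to+\infty$.}

\emph{(ii) There are $t_n\to+\infty$ and real numbers $x_n$, $\beta$, $\theta$ such that $u(t_n,x+x_n)\to e^{i(\beta x+\theta)}\phi(x)$ in $L^2$ and uniformly.}
\medskip

The same statement holds for negative $t$, since $\bar u(-t,x)$ is also a solution. We first show that the intensity identifies the algebraic wave.

\medskip\noindent\textbf{Lemma 3.} \emph{If a solution $U$ of Eq.~(\ref{nls}) satisfies $|U(t,x)|=\phi(x-X(t))$ for $0\le t\le1$, then $U$ is an algebraic wave.}
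\medskip

\noindent\emph{Proof.} Here $m=\mu(x-X(t))$. The law $m_t=-2j$ holds for $H^1$ solutions of any power, by approximation. Integrate it over $[0,t]\times\mathbb R$ and use conservation of momentum. This gives $X(t)=X(0)+2\beta t$ with $\beta=P_0^{-1}\int j\,dx$. The same law now reads $j=\beta\rho$. Since $U(0)$ has no zeros, its phase has derivative $\beta$. So $U(0)$ is the datum of an algebraic wave, and uniqueness applies. $\square$

\medskip\noindent\emph{Proof of Theorem 2.} We begin with two consequences of Lemma 2, valid for $P[v]<P_0$:
\begin{align}
&N[v]\le4P_0+1296\,K[v], \label{N1}\\
&N[v]\le2K[v]\quad\text{if }\|v\|_\infty\le\tfrac13 . \label{N2}
\end{align}
For (\ref{N1}), write $N=\int af^{4/3}\rho\,dx$. Then use $f^{4/3}\le3$ for $f\le2$, and $f^{4/3}\le4(f-1)^2$ for $f\ge2$.

For (\ref{N2}), write $K=Q+\frac13\int k|v|^5dx-\frac12N$, where $Q$ collects the two terms of Eq.~(\ref{K}) that contain $\rho_x$. Under the power-preserving dilation $v\mapsto\lambda^{1/2}v(\lambda x)$, the three parts scale as $\lambda^3$, $\lambda^{3/2}$ and $\lambda^2$. Letting $\lambda\to\infty$ in $K\ge0$ gives $Q\ge0$. Finally, $\frac13|v|^5\ge|v|^6$ when $|v|\le\frac13$.

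The alternatives clearly exclude each other. In view of (A), it remains to assume $\int_0^\infty\|u\|_6^6\,dt=\infty$ and prove (ii).

\emph{Step 1: choice of intervals.} Take $s<1$ in Eq.~(\ref{scale}) and put $\varepsilon=s^{-2}-1>0$. Then $P[v]<P_0$. By Lemma 1, $\int_0^T(K-\frac\varepsilon2N)\,dt$ is bounded in $T$, whereas $\int_0^\infty N\,dt=\infty$. Hence there are arbitrarily large integers $\tau$ with
\begin{equation}
\int_\tau^{\tau+1}K\,dt\le\varepsilon\int_\tau^{\tau+1}N\,dt. \label{good}
\end{equation}
Let $s_n\uparrow1$, with $\varepsilon_n<1/2$, and choose such integers $\tau_n\ge n$. Since $N>0$, inequalities (\ref{N2}) and (\ref{good}) show that the amplitude exceeds $1/3$ somewhere in each interval. We can thus choose $y_n$ so that
\[
v_n(t,x)=s_n^2\,u\big(s_n^2(\tau_n+t),\,s_n(y_n+x)\big)
\]
satisfies $\max_{0\le t\le1}|v_n(t,0)|>1/3$. By (\ref{N1}) and (\ref{good}), $\int_0^1K[v_n]\,dt\to0$.

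We pass to a subsequence along which $K[v_n(t)]\to0$ for almost every $t\in[0,1]$. By (C), we may also assume that $v_n\to U$ locally uniformly, where $U$ solves Eq.~(\ref{nls}). The limit is not zero, so $U(t)\ne0$ for every $t$ by conservation of power.

\emph{Step 2: identification of the limit.} Fix $t$ with $K[v_n(t)]\to0$. Along a further subsequence, the cumulative powers $m_n(x)$ of $v_n(t)$ converge locally uniformly to a function $m_*(x)$. It satisfies $\partial_xm_*=|U|^2$ and $|m_*|\le P_0/2$.

On the nonempty open set $\Omega=\{x:U(t,x)\ne0\}$ the function $m_*$ has positive derivative, so $|m_*|<P_0/2$ there. Thus $f_n\to|U|^3/a(m_*)^3>0$ on $\Omega$. Fatou's lemma in (\ref{key}) and continuity give $|U|=a(m_*)$ on $\Omega$.

Put $y=\mu^{-1}(m_*)$ on $\Omega$. Then $|U|=\phi(y)$ and $\phi(y)^2y_x=|U|^2$, so $y_x=1$. On each component of $\Omega$, therefore, $|U|$ is a translate of $\phi$. As $\phi$ has no zeros, a component cannot have a finite endpoint. Hence $\Omega=\mathbb R$.

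So $|U(t)|$ is a translate of $\phi$ for almost every $t\in[0,1]$. The translates form a closed subset of $L^2$, so this holds for every $t\in[0,1]$. By Lemma 3, $U$ is an algebraic wave.

\emph{Step 3: strong convergence.} We have $v_n(0)\to U(0)$ weakly in $L^2$, and $P[v_n]=s_n^3P_0\to P[U]$. The convergence is therefore strong. With $t_n=s_n^2\tau_n$,
\[
u(t_n,x+s_ny_n)=s_n^{-2}v_n(0,x/s_n)\longrightarrow U(0,x)\quad\text{in }L^2 .
\]
The $H^1$ bound makes the convergence uniform. A fixed translation gives (ii). $\square$

\medskip\noindent\textbf{Corollary 1.} \emph{Let $u\ne0$ be a solution of Eq.~(\ref{nls}) with $P[u]\le P_0$. Suppose that $|u(t+T,x)|=|u(t,x-x_0)|$ for some $T>0$ and $x_0$, and for all $t$, $x$. Then $u$ is an algebraic wave.}
\medskip

\noindent\emph{Proof.} The solution does not decay, so $P[u]=P_0$ and (ii) holds. We may assume $t_n\to t_*$ modulo $T$. By (B), for each fixed $t$ the $L^2$ distance from $|u(t_n+t)|$ to the translates of $\phi$ tends to zero. This distance is continuous and $T$-periodic. Hence $|u(t_*+t)|$ is a translate of $\phi$ for every $t$, and Lemma 3 applies. $\square$

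\begin{description}
\item[\textbf{5. Filaments in beams of arbitrary power}]
\end{description}

The threshold also applies separately to each persistent filament of a more powerful beam.

\medskip\noindent\textbf{Corollary 2.} \emph{Let $u$ be any solution of Eq.~(\ref{nls}). Let $X(t)$ be a Lipschitz path with $\liminf_{t\to\infty}|u(t,X(t))|=\delta>0$. Then}
\[
\lim_{\ell\to\infty}\,\liminf_{t\to\infty}\int_{|x-X(t)|\le\ell}|u|^2dx\ge P_0 .
\]

\noindent\emph{Proof.} Otherwise there are $P_1<P_0$ and $t_n\to\infty$ such that the power of $u(t_n)$ in $|x-X(t_n)|\le n$ is at most $P_1$. By (C), a subsequence of $u(t_n+t,X(t_n)+x)$ converges locally uniformly to a solution $U$, and $P[U]\le P_1$. For each $t$ the sequence $X(t_n+t)-X(t_n)$ is bounded, so $\|U(t)\|_\infty\ge\delta$. This contradicts Theorem 1. $\square$

\begin{description}
\item[\textbf{6. Rate of decay}]
\end{description}

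Once Theorem 1 has made the amplitude small, the pseudoconformal method of Ginibre and Velo \cite{GV} and Barab \cite{Barab} applies, in spite of the focusing term.

\medskip\noindent\textbf{Theorem 3.} \emph{Let $u$ be a solution of Eq.~(\ref{nls}) with $0<P[u]<P_0$ and $xu(0)\in L^2$. There are $c,C>0$, depending on $u$, such that for large $|t|$}
\[
c|t|^{-1/6}\le\|u(t)\|_3\le C|t|^{-1/6},\qquad\|u(t)\|_\infty\le C|t|^{-1/5}.
\]
The exponent $1/6$ is that of free diffraction.

\medskip\noindent\emph{Proof.} It suffices to treat $t>0$. The variance stays finite, and the virial identities hold \cite{Cazenave}:
\[
\frac d{dt}\int x^2\rho\,dx=4\int xj\,dx,\qquad\frac d{dt}\int xj\,dx=\int\Big(2|u_x|^2+\frac13|u|^3-\frac12|u|^4\Big)dx .
\]
Let $V=\int(\frac23|u|^3-\frac12|u|^4)\,dx$ and
\[
Z=\|xu+2itu_x\|_2^2+4t^2V=\int x^2\rho\,dx-4t\int xj\,dx+4t^2H .
\]
Then $dZ/dt=6tV+t\|u\|_4^4$.

By Theorem 1, $b(t)=\|u(t)\|_\infty\le1/3$ for large $t$. For such $t$ we have $V\ge\frac12\|u\|_3^3$ and $\|u\|_4^4\le2bV$. Consequently
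\begin{equation}
\frac{dZ}{dt}\le\frac{3+b}{2t}Z. \label{Z}
\end{equation}
Since $|xu+2itu_x|=2t\,|\partial_x(e^{-ix^2/4t}u)|\ge2t\,\big|\partial_x|u|\big|$, we also have
\begin{equation}
\|u\|_3^3\le\frac Z{2t^2},\qquad b^{5/2}\le\frac52\|u\|_3^{3/2}\,\big\|\partial_x|u|\big\|_2\le\frac{Z}{t^2}. \label{Zb}
\end{equation}
Inequality (\ref{Z}) with $b\le1/3$ gives $Z\le Ct^{5/3}$, and hence $b\le Ct^{-2/15}$. So $b/t$ is integrable at infinity, and a second use of (\ref{Z}) gives $Z\le Ct^{3/2}$. The upper bounds now follow from (\ref{Zb}).

For the lower bound, the first virial identity and (A) give $\|xu\|_2\le Ct$. At least half the power therefore lies in an interval $|x|\le C't$. H\"older's inequality then gives $P/2\le(2C't)^{1/3}\|u\|_3^2$. $\square$

\section{Conclusion}

We have shown that the bright algebraic wave fixes the exact self-trapping power (\ref{Pc}) of a waveguide with defocusing quadratic and focusing cubic response. Every finite-energy beam below this power disperses, while a solitary wave exists at the threshold and at every higher power. At the threshold, the algebraic wave is the only beam with periodic intensity, and every nondecaying beam approaches it along a sequence of distances. In a beam of any power, each persistent filament carries at least the threshold power.

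Some questions remain. We have not proved that the convergence in Theorem 2 holds as $t\to\infty$ rather than along a sequence, and we do not claim that the exponent $1/5$ in Theorem 3 is optimal. The weighted momentum identity has an analogue for other local nonlinearities. Lemma 2, however, uses the quadratic-cubic structure, so the scattering threshold for the exponents of Ref.~\cite{BFG} is not settled here.

\end{document}
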